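\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{main-theorem}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{remark*}{Remark}
\newtheorem*{sew}{Sewing Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[A Characterization of Conformal Weldings]{On the Converse of Carath\'eodory's Continuity Theorem: A Characterization of Conformal Weldings}
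\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carath\'eodory's Continuity Theorem and its generalizations tell when a given conformal map extends to the boundary. We study the converse question: which boundary identifications are produced by conformal maps? For every identification that closes up a planar open set, of any connectivity, into a sphere, we give a necessary and sufficient condition. In particular, we characterize conformal weldings. An orientation preserving circle homeomorphism $h$ is a welding if and only if there is a family of continuous functions $u$ on the circle such that (1) it contains peak functions at every point for which $u$ and $u\circ h$ have arbitrarily small $H^{1/2}$ seminorm, and (2) any two of its members trace a plane curve of zero area. The necessity rests on a second result: every nowhere dense compactum is sent onto a set of zero area by a homeomorphism of the sphere that is conformal on its complement. Finally, we characterize the identifications that have a solution with Sobolev removable seam. For weldings the criterion is that points have zero capacity and that composition with $h$ preserves the symplectic form of $H^{1/2}$.
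\end{abstract}

\maketitle

\section{Introduction}

We are given an open set $U\subset\Ch$, possibly with uncountably many boundary components, and a rule for gluing its boundary points. We want to know whether some conformal homeomorphism of $U$ extends continuously to $\overline U$ and glues exactly according to this rule.

Let us first recall the direct problem, in which the map is given. The classical answers are due to Carath\'eodory and to Osgood and Taylor; see \cite[Chapter 2]{Pom}.

\begin{Thm}[{\bf Continuity Theorem and OTC Theorem}]\label{A}
A conformal homeomorphism of the unit disk $\DD$ onto a domain $\Omega$ extends continuously to $\overline\DD$ exactly when $\partial\Omega$ is locally connected. The extension is injective exactly when $\partial\Omega$ is a Jordan curve.
\end{Thm}

Luo and Yao carried this over to infinite connectivity. In their theorem a generalized Jordan domain is a domain bounded by points and by a null sequence of Jordan curves.

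\begin{Thm}[{\bf\cite{LY}}]\label{B}
Let $\varphi$ map a generalized Jordan domain $U$ conformally onto $\Omega$. Suppose that the diameters of the components of $\partial\Omega$ are summable, and that the point components of $\partial U$, or those of $\partial\Omega$, make up a set of $\sigma$-finite length. Then $\varphi$ extends continuously to $\overline U$ exactly when all components of $\partial\Omega$ are locally connected.
\end{Thm}

These theorems attach a boundary identification to a conformal map, but they do not say which identifications occur. The best known instance is the following. If $f$ and $g$ map $\DD$ and $\Ch\setminus\overline\DD$ conformally onto the two sides of a Jordan curve, then by Theorem \ref{A} the map $h=g^{-1}\circ f$ is an orientation preserving homeomorphism of the unit circle $\T$. It is called a {\bf conformal welding} of the curve.

\begin{Thm}[{\bf Pfluger \cite{Pfl}, Oikawa \cite{Oik}, Bishop \cite{Bis}}]\label{C}
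Every quasisymmetric homeomorphism of $\T$ is a conformal welding. Some orientation preserving homeomorphisms of $\T$ are not weldings, but each of them agrees with a welding outside a set of arbitrarily small length.
\end{Thm}

Many more sufficient conditions are known. They come from degenerate Beltrami equations \cite{Leh,Dav,AJKS}, from circle chains and logarithmic capacity \cite{Bis}, and from Liouville quantum gravity \cite{She}. For gluings of a disk to itself, see \cite{LR}. To characterize the weldings is an old problem, discussed in \cite{Ham,Bis}, and to our knowledge no necessary and sufficient condition has been found. There has been much recent progress on neighboring questions. Proofs have been announced for Koebe's conjecture and for the rigidity of circle domains with removable boundary \cite{OAI1,OAI2}, and the uniqueness of welding is treated in \cite{Inj}. Our concern is existence, in the following general form.

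By {\bf sewing data} $(X,U)$ we mean an oriented topological sphere $X$ and a dense open set $U\subsetneq X$ that carries a complex structure compatible with the topology and the orientation. The set $U$ need not be connected. The compactum $E=X\setminus U$ is the {\bf seam}. A {\bf realization} is a homeomorphism $\varphi:X\to\Ch$ that is holomorphic on $U$.

\begin{sew}
Which sewing data have a realization?
\end{sew}

For example, let $U\subset\Ch$ be open, and let $q$ be a continuous map of $\overline U$ onto a sphere $X$ that identifies only boundary points and preserves orientation on $U$. A realization of $(X,q(U))$ is the same thing as a conformal homeomorphism of $U$ whose continuous extension exists and has the same fibers as $q$. Two disks glued by $h$ give the welding problem. One disk glued to itself gives the realization problem for laminations. The ends compactification of a planar domain gives the question whether the domain is conformal to the complement of a totally disconnected set.

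Let $\cD$ be the space of continuous functions $u:X\to\R$ that lie in $W^{1,2}_{\rm loc}(U)$ and satisfy
\[
D(u):=\int_U|\nabla u|^2<\infty .
\]
This space is determined by the sewing data. Two properties of a family $\cF\subset\cD$ will be relevant.

Firstly, points of $\Ch$ have zero capacity. If a realization exists, we may pull back smooth functions and get a family with the next property.

\smallskip\noindent
{\bf(Peaking)}. For each $x\in E$, each neighborhood $N$ of $x$ and each $\epsilon>0$, some $u\in\cF$ satisfies $u(x)=1$, $u=0$ on $X\setminus N$, and $D(u)<\epsilon$.
\smallskip

Secondly, $D(u)$ does not see what happens on the seam. If the realized seam has zero area, the same family also has the next property.

\smallskip\noindent
{\bf(Thinness)}. For all $u,v\in\cF$ the set $\{(u(x),v(x)):x\in E\}\subset\R^2$ has zero area.
\smallskip

Our first theorem says that these two properties decide the problem. This is so even though no assumption is made on the area of the realized seam.

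\begin{main-theorem}[{\bf Converse of the Continuity Theorem}]\label{main}
For any sewing data $(X,U)$ the following are equivalent:

(1) there is a realization;

(2) there is a realization $\varphi$ such that $\varphi(E)$ has zero area;

(3) $\cD$ contains a thin peaking family.
\end{main-theorem}

For weldings the criterion can be written on the circle. For a real function $u\in C(\T)$ put
\[
\|u\|^2=\sum_{n\in\Z}|n|\,|\widehat u(n)|^2,\qquad \|u\|_h^2=\|u\|^2+\|u\circ h\|^2 .
\]
Call $\cF\subset C(\T)$ {\bf $h$-peaking} if for each $\zeta\in\T$, each open arc $I\ni\zeta$ and each $\epsilon>0$, some $u\in\cF$ satisfies $u(\zeta)=1$, $u=0$ off $I$, and $\|u\|_h<\epsilon$.

\begin{main-theorem}[{\bf Characterization of Conformal Weldings}]\label{weld}
For an orientation preserving homeomorphism $h$ of $\T$ the following are equivalent:

(1) $h$ is a conformal welding;

(2) $h$ is a conformal welding of a curve of zero area;

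(3) there is a metric on $\T$, with the usual topology and zero two-dimensional Hausdorff measure, whose Lipschitz functions form an $h$-peaking family;

(4) there is an $h$-peaking family in which any two members $u,v$ trace a curve $(u,v)(\T)$ of zero area.
\end{main-theorem}

\begin{remark*}
The homeomorphism $h$ enters (4) only through the quadratic form $\|u\|_h^2$. The area condition does not involve $h$, and it is automatic for functions of bounded variation. This leads to an existence theorem in terms of logarithmic energy (Corollary \ref{BV}) and to a comparison principle for weldings (Corollary \ref{compare}). We do not know whether the area condition can be omitted altogether.
\end{remark*}

The implication $(1)\Rightarrow(2)$ in both theorems is a statement about arbitrary compacta, which is of interest by itself.

\begin{main-theorem}[{\bf Removal of Area}]\label{zero}
Let $E\subset\Ch$ be compact and nowhere dense. There are homeomorphisms $\psi$ of $\Ch$, arbitrarily close to the identity and conformal on $\Ch\setminus E$, such that $\psi(E)$ has zero area.
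\end{main-theorem}

For a domain, the extremal slit maps have an image whose complement has zero area \cite{AB}. Those maps may stretch points into slits and flatten continua. The content of Theorem \ref{zero} is that the topology can be kept.

Theorem \ref{main} involves the choice of a family, and the realization need not be unique. The usual route to uniqueness is through removability, and in that case no choice is needed. We call a compactum {\bf Sobolev removable} if it has zero area and every continuous function on $\Ch$ with finite Dirichlet integral on its complement lies in $W^{1,2}(\Ch)$. Quasicircles and boundaries of simply connected H\"older domains are examples \cite{JS}. Consider one more property.

\smallskip\noindent
{\bf(Stokes Condition)}. $\int_U du\wedge dv=0$ for all $u,v\in\cD$.

\begin{main-theorem}[{\bf Removable Seams}]\label{removable}
The data $(X,U)$ have a realization $\varphi$ with $\varphi(E)$ Sobolev removable if and only if $\cD$ is peaking and the Stokes Condition holds. The realization is then unique up to M\"obius transformations.

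In particular, $h$ is a conformal welding of a Sobolev removable curve if and only if $C(\T)$ is $h$-peaking and
\[
\sum_{n\in\Z} n\,\widehat{u\circ h}(-n)\,\widehat{v\circ h}(n)=\sum_{n\in\Z} n\,\widehat u(-n)\,\widehat v(n)
\]
for all $u,v\in C(\T)$ with $\|u\|_h,\|v\|_h<\infty$.
\end{main-theorem}

\begin{remark*}
Nag and Sullivan \cite{NS} showed that the quasisymmetric homeomorphisms are those which act on $H^{1/2}$ as bounded symplectic operators. Theorem \ref{removable} says that for removable welding one can give up boundedness, provided that the action remains symplectic and points keep zero capacity.
\end{remark*}

To construct a realization we keep the given structure on a large compact part of $U$. On the rest of $X$ we use finitely many test functions to build a surface of small area in $\R^m$, and we take the conformal structure of that surface. The scheme of approximating, uniformizing and passing to a limit is familiar from \cite{Bis} and from the work of Ntalampekos and Romney on metric surfaces \cite{NR}. The peaking property is the analogue of the point condition in Rajala's uniformization theorem \cite{Raj}, which Ikonen \cite{Iko} studied for glued hemispheres. The surfaces of small area come from a variant of the Federer--Fleming deformation \cite{FF}. For Theorem \ref{removable} we use instead a theorem of Cesari and Federer on Lebesgue area.

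Section \ref{s:zero} proves Theorem \ref{zero}. Section \ref{s:approx} constructs the approximate realizations. Section \ref{s:limit} passes to the limit and proves Theorem \ref{main} and the first part of Theorem \ref{removable}. Section \ref{s:weld} treats weldings and laminations. Standard facts on quasiconformal maps are taken from \cite{AIM}. We write $|A|$ for the area of a plane set $A$.

\section{Removing the Area of a Nowhere Dense Compactum}\label{s:zero}

The aim of this section is Theorem \ref{zero}. We begin with a local deformation that gives a definite area to the complement of a compactum, however thin that complement is. It is a quasiconformal substitute for the circular slit map.

\begin{lemm}\label{local}
There are absolute constants $c>0$ and $R>2$ with the following property. For every compact $A\subset\overline\DD$ with $0\notin A$ there is a quasiconformal homeomorphism $g$ of $\C$ such that
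\begin{itemize}
\item[(i)] $g$ is conformal on $\{|z|<R\}\setminus A$, and $g(z)=z$ for $|z|\ge2R$;
\item[(ii)] $g$ is smooth and $\|Dg-I\|\le1/3$ on $\{|z|\ge R\}$;
\item[(iii)] $|g(\DD\setminus A)|\ge c$.
\end{itemize}
\end{lemm}

\begin{proof}
Let $K\ge2$ and $k=(K-1)/(K+1)$, and let $S$ be the Beurling transform. For $p>2$ close to $2$, the equation
\[
\omega=-k\,\mathbf 1_A\,\overline{(1/z+S\omega)}
\]
has a solution in $L^p$ by the contraction principle. Let $\gamma$ be the Cauchy transform of $\omega$, and put $f(z)=ze^{\gamma(z)}$. Then $|\bar\partial f|\le k|\partial f|$, the map $f$ is holomorphic off $A$, and $f(z)=z+O(1)$ at infinity. Being quasiregular of degree one, $f$ is a quasiconformal homeomorphism.

On $\{|z|>1\}$ the map $f(z)=z+b_0+b_1/z+\cdots$ is univalent and omits $0$. Hence $|b_0|\le2$ and $\sum n|b_n|^2\le1$, which gives
\begin{equation}\label{near}
|f(z)-z|\le3\qquad(|z|\ge2).
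\end{equation}
In particular $|f|\le5$ on $\overline\DD$, and $|f(z)|\ge1$ for $|z|\ge4$.

Put $u=\log|f|$, and let $\sigma$ equal $K$ on $A$ and $1$ elsewhere. The equation for $\omega$ says that $\nabla\arg f$ is the rotation of $\sigma\nabla u$ through a right angle. So the Jacobian of $f$ is
\begin{equation}\label{jac}
J_f=|f|^2\sigma|\nabla u|^2 .
\end{equation}

We first show that $|f(A)|\to0$ as $K\to\infty$. Let $m(K)$ be the infimum of
\[
Q_K(a)=\int_\C|\nabla a|^2+(K-1)\int_A\big|\nabla(a+\log|z|)\big|^2
\]
over all real functions $a$ with $\nabla a\in L^2(\C)$. For $a=\operatorname{Re}\gamma$, the field $\nabla a+(K-1)\mathbf 1_A\nabla u$ is a rotation of $\nabla\operatorname{Im}\gamma$ through a right angle, so it is orthogonal to all $L^2$ gradients. Thus $\operatorname{Re}\gamma$ minimizes the convex functional $Q_K$. Using it as a competitor for $Q_{K/2}$ we get
\[
\frac K2\int_A|\nabla u|^2\le m(K)-m(K/2).
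\]
The function $m$ is nondecreasing. It is also bounded, since $0\notin A$ and some smooth compactly supported $a$ equals $-\log|z|$ near $A$. So the right side tends to $0$. By \eqref{jac}, $|f(A)|\le25K\int_A|\nabla u|^2\to0$.

Next we show that $f(\DD)$ contains a disk of fixed radius. Let $s=|f(z_1)|$ be the minimum of $|f|$ on $\T$, so that $f(\DD)\supset\{|w|<s\}$. Suppose that $s<1$, and put $L=\log(1/s)$ and $\bar u=\min\{\max\{u,-L\},0\}$. Since $\sigma\ge1$, \eqref{jac} gives
\[
\int_\C|\nabla\bar u|^2\le\int_{s<|w|<1}|w|^{-2}=2\pi L .
\]
The function $\bar u$ vanishes for $|z|\ge4$. It equals $-L$ on the continuum $\{|f|\le s\}$, which contains $0$ and $z_1$. Integrating along the lines perpendicular to the segment $[0,z_1]$, we find
\[
L\le\int_{|z|<4}|\nabla\bar u|\le(16\pi\cdot2\pi L)^{1/2}.
\]
Hence $s\ge s_0:=e^{-32\pi^2}$ in all cases. For large $K$ it follows that $|f(\DD\setminus A)|\ge c:=\pi s_0^2/2$.

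Finally, fix a smooth function $\theta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $g(z)=z+\theta(|z|/R)(f(z)-z)$. By \eqref{near} and the Cauchy estimates, (ii) holds when $R$ is a large absolute constant. Then $g$ is quasiregular and is the identity near infinity, so it is a homeomorphism.
\end{proof}

\begin{lemm}\label{step}
There is an absolute constant $\kappa>0$ with the following property. If $E\subset\C$ is compact and nowhere dense, then there are quasiconformal homeomorphisms $\psi$ of $\C$, conformal off $E$ and with $\sup|\psi(z)-z|$ arbitrarily small, such that $|\psi(E)|\le(1-\kappa)|E|$.
\end{lemm}

\begin{proof}
Assume $|E|>0$ and let $0<\epsilon<1$. By the density theorem and Vitali's covering theorem there are finitely many disjoint closed disks $B_i$, centered on $E$ and of radii $2Rr_i<\epsilon$, with
\[
\sum|B_i|>\tfrac12|E|,\qquad\sum|B_i\setminus E|<\epsilon .
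\]
Since $E$ is nowhere dense, we may translate the disks slightly so that these properties persist and the centers $z_i$ lie outside $E$. In $B_i$ apply Lemma \ref{local}, rescaled, to the set $E\cap\{|z-z_i|\le r_i\}$. Together with the identity outside the disks, this defines a quasiconformal map $G$ with $G(B_i)=B_i$. As $|G(E\cap B_i)|\le|B_i|-cr_i^2$, we have
\[
|G(E)|\le|E|+\epsilon-c\sum r_i^2\le(1-2\kappa)|E|+\epsilon,\qquad\kappa:=\frac c{16\pi R^2}.
\]

Off $E$, the map $G$ fails to be conformal only on
\[
N=\bigcup_i\{Rr_i\le|z-z_i|\le2Rr_i\}\setminus E .
\]
There its dilatation is at most $2$, and $|G(N)|\le2\epsilon$. Let $\mu$ be the Beltrami coefficient of $G^{-1}$ on $G(N)$, extended by zero. Let $H$ be the principal solution of $\bar\partial H=\mu\,\partial H$. Then $\psi=H\circ G$ is conformal off $E$.

We have $|\mu|\le1/3$, and $\mu$ lives on a subset of a fixed disk with area at most $2\epsilon$. So, as $\epsilon\to0$, the Neumann series shows that $\bar\partial H\to0$ in $L^2$ and in some $L^p$ with $p>2$. Consequently $H(z)-z\to0$ uniformly and $\partial H-1\to0$ in $L^2$. Since
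\[
|\psi(E)|\le\int_{G(E)}|\partial H|^2\le\big(|G(E)|^{1/2}+\|\partial H-1\|_{L^2}\big)^2,
\]
every small $\epsilon$ gives a map as required.
\end{proof}

\begin{proof}[{\bf Proof for Theorem \ref{zero}}]
After a rotation of the sphere, $E\subset\C$. Repeated use of Lemma \ref{step} gives homeomorphisms $\Psi_n=\psi_n\circ\cdots\circ\psi_1$, conformal off $E$, with $|\Psi_n(E)|\to0$. We measure distances spherically. Once $\Psi_n$ is chosen, pick $\delta_n>0$ with two properties:
\begin{itemize}
\item the closed $\delta_n$-neighborhood of $\Psi_n(E)$ has area less than $|\Psi_n(E)|+1/n$;
\item $\Psi_n$ sends any two points at distance at least $1/n$ to points at distance more than $2\delta_n$.
\end{itemize}
Choose the later maps $\psi_j$ so that their displacements add up to less than $\delta_n$. Then $\Psi_n$ converges uniformly to a continuous injection $\psi$ of $\Ch$, hence to a homeomorphism. It is conformal off $E$, and $|\psi(E)|=0$. The total displacement can be taken as small as we like.
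\end{proof}

\section{Approximate Realizations}\label{s:approx}

Fix sewing data $(X,U)$. We call $F=(u_1,\ldots,u_m)\in\cD^m$ {\bf admissible} in either of two cases:
\begin{itemize}
\item[(a)] the functions $u_1,\ldots,u_m$ form a thin family;
\item[(b)] $\cD$ is peaking and satisfies the Stokes Condition.
\end{itemize}
Admissibility is not affected if we change $F$ within $\cD^m$ while keeping its values on $E$. Nor is it affected if we append components that vanish on $E$. Our target is the following.

\begin{theo}\label{approx}
Let $F=(u_1,\ldots,u_m)$ be admissible, let $K_0\subset U$ be compact, and let $\epsilon>0$. There are a homeomorphism $\varphi:X\to\Ch$, holomorphic near $K_0$, and continuous functions $w_j\in W^{1,2}(\Ch)$ such that
\[
\sup_X|w_j\circ\varphi-u_j|<\epsilon,\qquad\int_{\Ch}|\nabla w_j|^2<D(u_j)+\epsilon\qquad(1\le j\le m).
\]
\end{theo}

The proof has two parts. We first approximate $F$ near the seam by a surface of small area. Then we use that surface to define a conformal structure.

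\subsection{Surfaces of Small Area Near the Seam}
We need coordinates near the seam, and any choice will do.

\begin{lemm}\label{model}
For each compact $K\subset U$ there is a homeomorphism $\chi:X\to\Ch$ that is holomorphic near $K$.
\end{lemm}

\begin{proof}
Enclose $K$ in the interior of a compact smoothly bounded surface in $U$. The closure of the complement of this surface is a compact topological surface, hence is smoothable. Gluing along collars, we get a smooth structure on $X$ that agrees with the given one near $K$. Choose a Riemannian metric that is conformal near $K$, and uniformize with the orientation of $X$.
\end{proof}

For a Lipschitz map $G$ of a surface into $\R^m$, write $\Area(G)=\int|G_x\wedge G_y|$.

\begin{lemm}\label{small}
Let $F$ be admissible and smooth on $U$. Let $K\subset U$ be a nonempty compact smoothly bounded surface, let $Z=X\setminus\operatorname{int}K$, and let $\eta>0$. There are a homeomorphism $\chi:X\to\Ch$, holomorphic near $K$, and a map $G:Z\to\R^m$, Lipschitz in the coordinate $\chi$, such that
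\[
\sup_Z|G-F|<\eta,\qquad\Area(G)\le\eta+\sum_{i<j}\int_{U\setminus K}|du_i\wedge du_j| .
\]
\end{lemm}

\begin{proof}[{\bf Proof for Lemma \ref{small} in case (a)}]
Let $\delta>0$. For $a\in[0,\delta]^m$ put $\Lambda_i=a_i+\delta\Z$. Let $T$ be the set of points $x\in Z$ such that $u_i(x)\in\Lambda_i$ for at least two indices $i$. By thinness and Sard's theorem, almost every $a$ has these properties:
\begin{itemize}
\item for $i<j$, the lattice $\Lambda_i\times\Lambda_j$ misses $(u_i,u_j)(E\cup\partial K)$ and the critical values of $(u_i,u_j)|_U$;
\item no point $x\in U$ has $u_i(x)\in\Lambda_i$ for three indices.
\end{itemize}
Then $T$ is a compact discrete subset of $U\setminus K$, so it is finite. By the area formula, the mean of $\delta^2\,\#T$ over $a$ is $\sum_{i<j}\int_{U\setminus K}|du_i\wedge du_j|$. Fix an $a$ as above for which $\delta^2\,\#T$ does not exceed this mean.

Surround the points $x\in T$ by small disjoint closed disks $\Delta_x\subset U\setminus K$. If $i,j$ are the two indices belonging to $x$, we require that $(u_i,u_j)$ embed $\Delta_x$ with oscillation less than $\delta/4$, and that every other $u_l$ avoid $\Lambda_l$ on $\Delta_x$. By compactness there is $\tau\in(0,\delta/4)$ such that the inequality
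\[
\dist(u_l,\Lambda_l)\le2\tau
\]
holds for at most one index $l$ at each point of $Z$ outside the disks, and only for $l\in\{i,j\}$ on $\Delta_x$.

By Lemma \ref{model}, choose $\chi$ holomorphic near $K$ and near the disks. Choose $F'=(u_1',\ldots,u_m')$, smooth in the coordinate $\chi$, with $|F'-F|<\tau$ on $X$ and $F'=F$ on the disks. Let $s_l:\R\to\R$ be the following continuous staircase. On each interval $[\lambda-\tau,\lambda+\tau]$ with $\lambda\in\Lambda_l$ it rises linearly from $\lambda-\delta/2$ to $\lambda+\delta/2$, and between these intervals it is constant. Put
\[
G=(s_1\circ u_1',\ldots,s_m\circ u_m').
\]
Then $|G-F|\le2\sqrt m\,\delta$, which is less than $\eta$ for small $\delta$.

Near a point of $Z$ outside the disks, all components of $G$ but at most one are constant. So this part of $Z$ contributes no area. On $\Delta_x$ only two components vary, and the area is
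\[
\int_{\Delta_x}s_i'(u_i)\,s_j'(u_j)\,|du_i\wedge du_j|\le\delta^2 .
\]
Therefore $\Area(G)\le\delta^2\,\#T$.
\end{proof}

Case (b) is used only for Theorem \ref{removable}. Here $(u,v)(E)$ may well have interior points. The next lemma shows that the seam nevertheless carries no topological degree.

\begin{lemm}\label{degree}
Assume (b). Let $\Phi=(u,v)\in\cD^2$, and let $O\subset X$ be open. Then
\[
\int_{\R^2\setminus\Phi(\partial O)}|\deg(\Phi,O,y)|\,dy\le\int_{O\cap U}|du\wedge dv| .
\]
\end{lemm}

\begin{proof}
The space $\cD$ is closed under composition with smooth functions of several variables. It contains $C_c^\infty(U)$ and is peaking, so it separates points. By the Stone--Weierstrass theorem it is dense in $C(X)$.

Let $\alpha$ be a smooth $2$-form on the unit sphere $S^2\subset\R^3$. We claim that every map $P:X\to S^2$ with components in $\cD$ satisfies
\begin{equation}\label{deg}
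\int_UP^*\alpha=\deg P\int_{S^2}\alpha .
\end{equation}
The two projections of $M=\{(p,q)\in S^2\times S^2:p\ne-q\}$ onto $S^2$ are homotopic. So the two pullbacks of $\alpha$ to $M$ differ by an exact form $\sum_{l=1}^6da_l\wedge dx_l$, where the $x_l$ are the coordinates of $\R^6$. If $P_0$ and $P_1$ are nowhere antipodal, we pull this form back by $(P_0,P_1)$. The Stokes Condition then gives $\int_UP_0^*\alpha=\int_UP_1^*\alpha$. By density, any two homotopic maps with components in $\cD$ are joined by a finite chain of such pairs. By Hopf's theorem, each homotopy class contains a map that is smooth on $U$ and constant outside a closed disk in $U$. For that map \eqref{deg} is classical. This proves the claim.

Now let $B$ be an open disk whose closure misses $\Phi(\partial O)$. Take a smooth map $\pi:\R^2\to S^2$ that is constant off $B$ and sends $B$ diffeomorphically, preserving orientation, onto the complement of that constant value. Let $P$ equal $\pi\circ\Phi$ on $O$ and the same constant elsewhere. It is constant near $\partial O$, so its components lie in $\cD$. Its degree is $\deg(\Phi,O,y)$ for $y\in B$. Thus \eqref{deg} gives
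\[
\int_{O\cap U}\rho(\Phi)\,du\wedge dv=\int\rho(y)\deg(\Phi,O,y)\,dy
\]
for all $\rho\in C_c^\infty(B)$. By a partition of unity the same holds for all $\rho\in C_c^\infty(\R^2\setminus\Phi(\partial O))$. Take the supremum over $|\rho|\le1$.
\end{proof}

We combine this with the following result from the theory of surface area. It joins Federer's inequality between the Lebesgue area of a surface and those of its plane projections \cite{Fed} with the evaluation of the Lebesgue area of plane maps \cite{Ces}.

\begin{theorem*}[{\bf Cesari--Federer}]
Let $Z\subset\C$ be a compact surface with piecewise smooth boundary, and let $F=(u_1,\ldots,u_m):Z\to\R^m$ be continuous. Put $\Phi_{ij}=(u_i,u_j)$, and let $V_{ij}$ be the supremum of
\[
\sum_l\int_{\R^2\setminus\Phi_{ij}(\partial O_l)}|\deg(\Phi_{ij},O_l,y)|\,dy
\]
over all finite families of disjoint domains $O_l\subset Z$. Then $F$ is a uniform limit of Lipschitz maps $G_n$ with $\liminf\Area(G_n)\le\sum_{i<j}V_{ij}$.
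\end{theorem*}

\begin{proof}[{\bf Proof for Lemma \ref{small} in case (b)}]
Take $\chi$ from Lemma \ref{model}, sending an interior point of $K$ to $\infty$. By Lemma \ref{degree} we have $V_{ij}\le\int_{U\setminus K}|du_i\wedge du_j|$. Apply the theorem above on $\chi(Z)$.
\end{proof}

\subsection{From Small Area to Small Energy}
It remains to attach $G$ to $F|_K$ without creating area, and then to change the conformal structure on $Z$.

\begin{proof}[{\bf Proof for Theorem \ref{approx}}]
We may assume that $m\ge3$. We may also assume that $F$ is smooth on $U$. Indeed, mollification with a locally finite partition of unity on $U$ gives an error that is as small as we like, uniformly and in energy, and that tends to zero at $E$.

Choose a compact smoothly bounded surface $K\subset U$, containing $K_0$ in its interior, such that
\[
\sum_{i<j}\int_{U\setminus K}|du_i\wedge du_j|<\epsilon/40 .
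\]
Since $m\ge3$, after a small smooth perturbation near $\partial K$ we may assume that $F$ embeds $\partial K$. Put $\Gamma=F(\partial K)$.

For small $\tau>0$ define $\Pi:\R^m\to\R^m$ as follows. On the $\tau$-neighborhood of $\Gamma$ it is the nearest point projection onto $\Gamma$. Outside the $2\tau$-neighborhood it is the identity. In between it is linear along each normal ray. Then $\Pi$ is $3$-Lipschitz and moves points by at most $\tau$. The maps $\Pi\circ F$ and $F$ agree outside $\{0<\dist(F,\Gamma)<2\tau\}$, and these sets decrease to the empty set as $\tau\to0$. So we can fix $\tau<\epsilon/40$ such that
\begin{equation}\label{onK}
\int_K|\nabla(\Pi\circ F)_j|^2<D(u_j)+\epsilon/2\qquad(1\le j\le m).
\end{equation}

Take $\chi$ and $G$ from Lemma \ref{small} with $\eta=\tau/2$, and identify $X$ with $\Ch$ by $\chi$. Choose a collar of $\partial K$ in $Z$ so thin that on it $\chi$ is holomorphic and $\dist(F,\Gamma)<\tau/2$. Let $G'$ equal $F$ on $K$, equal $G$ on the part of $Z$ beyond the collar, and interpolate linearly between $F$ and $G$ across the collar. Put $\widetilde F=\Pi\circ G'$. This map is Lipschitz, and $|\widetilde F-F|<\epsilon$. It sends the collar into the curves $\Gamma$, so the collar contributes no area. Hence
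\[
\Area(\widetilde F|_Z)\le9\Area(G)<\epsilon/2 .
\]

Let $g_0$ be the spherical metric. On $Z$ consider the measurable Riemannian metric
\[
g=\sum_jd\widetilde F_j\otimes d\widetilde F_j+t\,g_0 .
\]
For small $t>0$ its total area is less than $\epsilon/2$. Each $d\widetilde F_j$ has $g$-norm at most $1$, so
\begin{equation}\label{onZ}
\int_Z|d\widetilde F_j|_g^2\,dA_g<\epsilon/2 .
\end{equation}
The conformal class of $g$ on $Z$, together with the standard one on $K$, has bounded dilatation. By the measurable Riemann mapping theorem, a quasiconformal map $\varphi$ carries it to the standard structure. This map is holomorphic in the interior of $K$. The functions $w_j=\widetilde F_j\circ\varphi^{-1}$ are continuous and lie in $W^{1,2}(\Ch)$. By conformal invariance, the Dirichlet integral of $w_j$ is the sum of the left sides of \eqref{onK} and \eqref{onZ}.
\end{proof}

\section{Converse of Carath\'eodory's Continuity Theorem}\label{s:limit}

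We now pass to the limit. We use the chordal metric and the classical Loewner estimate on the sphere \cite[Chapters 8--9]{Hei}. It gives a decreasing function $\lambda:(0,\infty)\to(0,\infty)$, with $\lambda(t)\to\infty$ as $t\to0$, such that
\begin{equation}\label{loewner}
\int_{\Ch}|\nabla w|^2\ge\lambda\left(\frac{\dist(B,B')}{\min\{\diam B,\diam B'\}}\right)
\end{equation}
whenever $B,B'$ are non-degenerate continua and $w\in W^{1,2}(\Ch)$ is continuous, with $w\ge3/4$ on $B$ and $w\le1/4$ on $B'$.

\begin{theo}\label{limit}
Let $\cF\subset\cD$ be a peaking family all of whose finite tuples are admissible. Then there is a realization $\varphi$ such that, for every $u\in\cF$,
\begin{equation}\label{energy}
u\circ\varphi^{-1}\in W^{1,2}(\Ch),\qquad\int_{\Ch}|\nabla(u\circ\varphi^{-1})|^2\le D(u).
\end{equation}
\end{theo}

\begin{proof}
Add $C_c^\infty(U)$ to $\cF$. Tuples remain admissible, and now the peaking property holds at every point of $X$. The space $\cD$ is separable in the norm $\sup|u|+D(u)^{1/2}$, so we can choose a sequence $u_1,u_2,\ldots$ that is dense in $\cF$.

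Apply Theorem \ref{approx} to $(u_1,\ldots,u_n)$, with $\epsilon=1/n$ and with compact sets whose interiors exhaust $U$. This gives homeomorphisms $\varphi_n:X\to\Ch$. Composing with M\"obius transformations, we may assume that they all send three fixed points $p_1,p_2,p_3$ to $0,1,\infty$. By density, every $u\in\cF$ has continuous approximants $w_n\in W^{1,2}(\Ch)$ with
\begin{equation}\label{wn}
w_n\circ\varphi_n\to u\ \text{ uniformly},\qquad\limsup_n\int_{\Ch}|\nabla w_n|^2\le D(u).
\end{equation}

Let $x\in X$ and $\epsilon>0$. Let $N\ni x$ be a Jordan domain containing at most one of the points $p_l$. Put $B'=X\setminus N$, so that $\diam\varphi_n(B')\ge1$ for all $n$. Choose $u\in\cF$ with $u(x)=1$, $u=0$ on $B'$ and $D(u)<\epsilon$. Choose a closed disk neighborhood $B$ of $x$ on which $u\ge7/8$. By \eqref{loewner} and \eqref{wn}, for all large $n$ we have
\begin{equation}\label{key}
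\lambda\left(\frac{\dist(\varphi_n(B),\varphi_n(B'))}{\min\{\diam\varphi_n(B),\diam\varphi_n(B')\}}\right)<\epsilon .
\end{equation}

Given $d\in(0,1)$, take $\epsilon=\lambda(2/d)$. Then \eqref{key} forces $\diam\varphi_n(B)<d$ for large $n$. So the sequence is equicontinuous at each point. Passing to a subsequence, we may assume that $\varphi_n\to\varphi$ uniformly. The limit is continuous, nonconstant, and holomorphic on $U$.

We claim that $\varphi$ is injective. Otherwise some fiber has at least two points. It is a proper closed subset of $X$, so it contains a point $x$ of its own boundary. Let $y\ne x$ be another point of the fiber. Make the above choices at $x$, with $\epsilon=1$ and $y\notin N$. The set $\varphi(B)$ is not a point, since $B$ is a neighborhood of $x$. So the diameters in \eqref{key} stay bounded below. The distance tends to $0$, since $\varphi(x)=\varphi(y)$. Hence the left side of \eqref{key} tends to infinity, a contradiction.

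A continuous injection between spheres is a homeomorphism, so $\varphi$ is a realization. Moreover $\varphi_n^{-1}\to\varphi^{-1}$ uniformly. So the functions $w_n$ in \eqref{wn} converge uniformly to $u\circ\varphi^{-1}$, and \eqref{energy} follows by weak compactness.
\end{proof}

\begin{proof}[{\bf Proof for Theorem \ref{main}}]
If $\varphi$ is a realization, then $\varphi(E)$ is compact and nowhere dense. Composing with the map from Theorem \ref{zero} gives $(1)\Rightarrow(2)$.

If $\varphi(E)$ has zero area, let $\cF=\{w\circ\varphi:w\in C^\infty(\Ch)\}$. This family is peaking because points of $\Ch$ have zero capacity. It is thin because smooth maps between surfaces preserve null sets. So $(2)\Rightarrow(3)$.

Finally, $(3)\Rightarrow(1)$ is Theorem \ref{limit} in case (a).
\end{proof}

\begin{proof}[{\bf Proof for the first part of Theorem \ref{removable}}]
Suppose that $\varphi(E)$ is Sobolev removable. Then $\varphi$ identifies $\cD$ with the continuous functions in $W^{1,2}(\Ch)$, and integrals over $U$ with integrals over $\Ch$. This space is peaking, and $\int_{\Ch}du\wedge dv=0$ by smooth approximation.

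Conversely, apply Theorem \ref{limit} to $\cF=\cD$. By \eqref{energy}, every continuous function with finite Dirichlet integral off $\varphi(E)$ lies in $W^{1,2}(\Ch)$, and its gradient vanishes almost everywhere on $\varphi(E)$. Applied to the three coordinate functions of the sphere, this shows that $\varphi(E)$ has zero area. So $\varphi(E)$ is Sobolev removable.

Let $\psi$ be any other realization. The coordinates of $\psi\circ\varphi^{-1}$ in $\R^3$ have finite Dirichlet integral off $\varphi(E)$, because the map is conformal there and the sphere has finite area. So they lie in $W^{1,2}(\Ch)$. By Weyl's lemma $\psi\circ\varphi^{-1}$ is holomorphic everywhere, hence is a M\"obius transformation.
\end{proof}

\section{Conformal Weldings and Laminations}\label{s:weld}

In this section $X$ is obtained from one or two closed disks by identifying boundary points, and $U$ is the union of the open disks. We assume that no boundary circle is collapsed to a point. For $u\in C(E)$, let $\|u\|_E^2$ be the sum of the numbers $\|\cdot\|^2$ for the pullbacks of $u$ to the boundary circles. By the Dirichlet principle, $u$ extends to a member of $\cD$ exactly when $\|u\|_E<\infty$. The least energy of an extension is $2\pi\|u\|_E^2$, and it is attained by the harmonic extension.

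\begin{lemm}\label{trace}
Let $\cF\subset C(E)$. The family of all functions in $\cD$ whose restriction to $E$ lies in $\cF$ is peaking if and only if the following holds. For each $x\in E$, each neighborhood $I$ of $x$ in $E$ and each $\epsilon>0$, some $u\in\cF$ has $u(x)=1$, $u=0$ on $E\setminus I$, and $\|u\|_E<\epsilon$.
\end{lemm}

\begin{proof}
The ``only if'' part follows by restriction. For the ``if'' part, let $N$ be an open neighborhood of $x$ in $X$. Choose a compact neighborhood $N'\subset N$ of $x$ whose preimage omits an open arc of each boundary circle. On each closed disk fix a smooth function $\theta$ that equals $1$ over $N'$ and $0$ over $X\setminus N$.

Let $u\in\cF$ satisfy $u(x)=1$ and vanish on $E\setminus N'$, and let $\tilde u$ be its harmonic extension. The product $\theta\tilde u$ has boundary values $u$ on each disk. So it is continuous on $X$, and it vanishes off $N$. Since $u$ vanishes on a fixed arc of each circle, the Poincar\'e inequality gives $\|\tilde u\|_{L^2}\le C\|u\|_E$. Hence $D(\theta\tilde u)\le C'\|u\|_E^2$, with $C'$ independent of $u$. This can be made arbitrarily small.
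\end{proof}

For an orientation preserving homeomorphism $h$ of $\T$, glue each $\zeta\in\partial\DD$ to the point $h(\zeta)$ on the boundary of $\Ch\setminus\overline\DD$. This gives sewing data which, by Theorem \ref{A}, have a realization exactly when $h$ is a conformal welding. Parametrize the seam by the second circle. Then $\|u\|_E=\|u\|_h$, and the condition in Lemma \ref{trace} says that $\cF$ is $h$-peaking.

\begin{proof}[{\bf Proof for Theorem \ref{weld}}]
The implication $(1)\Rightarrow(2)$ is contained in Theorem \ref{main}. Given (2), pull back the chordal metric of the curve to $\T$ by the exterior conformal map $g$. This metric has zero two-dimensional Hausdorff measure. Its Lipschitz functions include $w\circ g$ for all $w\in C^\infty(\Ch)$, and these form an $h$-peaking family by Lemma \ref{trace}. So $(2)\Rightarrow(3)$.

Lipschitz maps preserve sets of zero two-dimensional Hausdorff measure, so $(3)\Rightarrow(4)$. Given (4), Lemma \ref{trace} provides a thin peaking family in $\cD$, and Theorem \ref{main} gives (1).
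\end{proof}

\begin{proof}[{\bf Proof for the second part of Theorem \ref{removable}}]
By Lemma \ref{trace}, $\cD$ is peaking exactly when $C(\T)$ is $h$-peaking. For continuous functions of finite energy on the closed disk, with boundary values $u$ and $v$, we have
\[
\int_\DD du\wedge dv=2\pi i\sum_nn\,\widehat u(-n)\,\widehat v(n).
\]
On the exterior disk the same formula holds with the opposite sign. So the Stokes Condition is the stated identity.
\end{proof}

The same argument applies to one disk. It describes the identifications in Theorem \ref{A} when the image domain is dense.

\begin{theo}\label{lamination}
Let $\sim$ be a closed equivalence relation on $\T$, with more than one class, such that $\overline\DD/\!\sim$ is a sphere. The following are equivalent.

(1) Some conformal homeomorphism of $\DD$ extends continuously to $\overline\DD$ and identifies exactly the equivalent points.

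(2) There is a family $\cF\subset C(\T)$ of functions constant on the classes, any two of which trace a curve of zero area, with this property: for each class, each neighborhood of it and each $\epsilon>0$, some $u\in\cF$ equals $1$ on the class, vanishes off the neighborhood, and has $\|u\|<\epsilon$.
\end{theo}

\begin{proof}
Combine Theorem \ref{main} with Lemma \ref{trace}.
\end{proof}

We conclude with two consequences of Theorem \ref{weld} in which the area condition no longer appears. Recall that for a continuous function $u$ of bounded variation, $\|u\|^2$ is a constant multiple of the logarithmic energy of the signed measure $du$.

\begin{coro}\label{BV}
Let $h$ be an orientation preserving homeomorphism of $\T$. Suppose that for every $\zeta\in\T$ there are continuous functions $u_n$ of bounded variation such that $u_n(\zeta)=1$, the supports of $u_n$ shrink to $\zeta$, and $\sup_n\|u_n\|_h<\infty$. Then $h$ is a conformal welding.
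\end{coro}

\begin{proof}
The pairs $(u_n,u_n\circ h)$ are bounded in $H^{1/2}\oplus H^{1/2}$, and their supports shrink to points. So they tend weakly to zero. By Mazur's lemma, every tail of the sequence has finite convex combinations $u$ with $\|u\|_h$ arbitrarily small. Hence the continuous functions of bounded variation are $h$-peaking. Any two of them trace a rectifiable curve, which has zero area.
\end{proof}

The bound and the sequence of scales may depend on $\zeta$ in an arbitrary way. The measures $du_n$ may be singular, so that the hypothesis at $\zeta$ may involve $h$ only on a set of zero length.

\begin{coro}[{\bf Comparison Principle}]\label{compare}
Let $h$ be a conformal welding, and let $k$ be an orientation preserving homeomorphism of $\T$. If there is a constant $C$ such that
\[
\|u\circ k\|\le C\big(\|u\|+\|u\circ h\|\big)\qquad\text{for all }u\in C(\T),
\]
then $k$ is a conformal welding.
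\end{coro}

\begin{proof}
The family given for $h$ by Theorem \ref{weld}(4) is also $k$-peaking.
\end{proof}

When $h$ is the identity, the hypothesis says that $k$ is quasisymmetric \cite{NS}, and we recover Pfluger's theorem. Corollary \ref{compare} puts an arbitrary welding in place of the identity.

\end{document}
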